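\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{ytableau}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{conv}[theorem]{Convention}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\defi}[1]{{\bf\upshape\sffamily #1}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\bbs}{\mathbb{S}}
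\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\tor}{\operatorname{Tor}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\topd}{\operatorname{end}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{Ribbon Cycles and the Eisenbud--Huneke--Ulrich Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Eisenbud, Huneke and Ulrich over every field: if an $\m$-primary ideal $I$ of a polynomial ring in $n$ variables is generated in degree $d$ and its resolution is linear for $s$ steps, then $I^t=\m^{td}$ for all $t\geq (n-1)/s$. This exponent is optimal. The conjecture is one case of a regularity bound for all powers of $I$, which holds for modules over any standard graded algebra. The proof realizes $I^{j-1}/I^j$ as a quotient of the homology of a tensor power of a truncated resolution, by means of explicit cycles that are signed sums over ribbon diagrams. As applications, we bound the degrees of the equations of the Rees algebra and, in characteristic $0$, we show that the symmetric powers of $I$ become Koszul modules and prove a sheaf-theoretic strengthening of the conjecture.
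\end{abstract}

\maketitle

\section{Introduction}

\subsection{Koszul Modules and Powers of Ideals}

A graded module is \defi{Koszul} if it is generated in one degree and has a linear free resolution. The basic examples are the powers of the homogeneous maximal ideal $\m$ of a Koszul algebra. VandeBogert \cite{VdB} describes their resolutions by Schur functors of ribbon diagrams, and uses ribbons to build many more Koszul modules in a characteristic-free way. This paper is about a problem in the opposite direction: if only the beginning of the resolution of an ideal is linear, how soon must its powers be Koszul?

Let $S=\kk[x_1,\dots,x_n]$ be a polynomial ring over a field, and let $I$ be an $\m$-primary ideal generated by forms of degree $d$. The resolution of $I$ is \defi{linear for $s$ steps} if $\tor_l^S(I,\kk)$ is concentrated in degree $d+l$ for $0\leq l\leq s$. When $s=1$, this says that $I$ is \defi{linearly presented}. An $\m$-primary ideal is a Koszul module exactly when it is a power of $\m$, and the expected answer to our question is the following.

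\begin{conj}[{Eisenbud--Huneke--Ulrich \cite[Conjectures 1.1 and 1.4]{EHU}}]\label{conj:EHU}
If the resolution of $I$ is linear for $s\geq1$ steps, then $I^t=\m^{td}$ for all $t\geq (n-1)/s$. In particular, if $I$ is linearly presented, then $I^{n-1}=\m^{(n-1)d}$.
\end{conj}

The second assertion is due to Eisenbud and Ulrich. Geometrically, the forms in $I_d$ define a projection of the $d$th Veronese variety, and the conjecture says that hypersurfaces of degree $t$ cut out a complete linear system on it. The striking feature is that the bound involves neither $d$ nor the number of generators.

Eisenbud, Huneke and Ulrich \cite{EHU} proved the conjecture for monomial ideals, and for $s\geq (n-1)/2$, which covers $n\leq3$. They also proved that $I^t=\m^{td}$ for $t\gg0$, with no effective bound. Dao and Eisenbud \cite{DE} studied the regularity of monomial ideals with partly linear resolutions. Raicu, Sam, Weyman and Yang \cite{RSWY} treated a family of ideals coming from powers of binary forms. To our knowledge, the best general result is an effective exponent, quadratic in $n$, obtained in characteristic $0$ by F.~Yang \cite{Y}, who also proposed weakening the hypothesis to a condition on sheaves.

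\begin{theorem}\label{thm:introEHU}
Conjecture \ref{conj:EHU} holds over every field. For all $n\geq2$ and $s\geq1$, there is an ideal satisfying its hypotheses for which $I^t\neq\m^{td}$ whenever $1\leq t<(n-1)/s$.
\end{theorem}

\subsection{The Regularity of Every Power}

The proof also controls the powers that come before the threshold, and the ambient ring does not have to be regular. In the next statement, linearity refers to the free resolution over $R$, and $\reg G$ is defined by local cohomology.

\begin{theorem}\label{thm:introReg}
Let $R$ be a standard graded algebra over a field, and let $I\subset R$ be an $\m$-primary ideal, generated in degree $d$, whose resolution is linear for $s\geq1$ steps. Let $G$ be a finitely generated graded $R$-module of dimension $n$. For $j\geq1$, set
$$\tau:=\max\left\{j,\ \left\lceil\frac{n+j-1}{s+1}\right\rceil\right\}.$$
Then $G/I^jG$ vanishes in all degrees $\geq \reg G+\tau(d-1)+j$. In particular, if $R=S$, then
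$$\reg I^j\leq \tau(d-1)+j.$$
\end{theorem}

We have $\tau=j$ exactly when $j\geq(n-1)/s$, and this is where Conjecture \ref{conj:EHU} comes from. Example \ref{ex:sharp} gives ideals that attain the last bound whenever $s+1$ divides $n+j-1$.

\subsection{Ribbon Cycles}

Let $F$ be the resolution of $S/I$, cut off at the end of its linear part. A tensor power $F^{\otimes t}$ is a long complex whose twists are known, and away from the origin it has homology only at its far end. A standard argument, going back to Gruson, Lazarsfeld and Peskine \cite{GLP}, then bounds the degrees in which its lower homology can live. For $t=2$ the first homology is $\tor_1^S(S/I,S/I)=I/I^2$, and bounding this module is how the case $s\geq(n-1)/2$ is proved in \cite{EHU}.

The new point is that $H_{j-1}(F^{\otimes t})$ surjects onto $I^{j-1}/I^j$ for every $j\leq t$, although $F$ may have length only $2$. The cycles that show this share the feature of ribbons that is exploited in \cite{VdB}: only adjacent tensor factors interact. Each factor has at most two neighbors, so no syzygies beyond the presentation of $I$ are needed, and nothing is ever divided by an integer.

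\begin{example}
Let $u,v\in I$. Choose $e_u,e_v\in F_1$ lying over them, and $f\in F_2$ with $\partial f=ue_v-ve_u$. The cycle in $F^{\otimes3}$ that maps to $uv\in I^2/I^3$ has one term for each ribbon with three boxes:
\[
\ytableausetup{boxsize=0.7em,centertableaux}
\begin{array}{ccccccc}
e_u\otimes e_v\otimes1&-&e_u\otimes1\otimes e_v&-&1\otimes f\otimes1&+&1\otimes e_u\otimes e_v.\\[6pt]
\ydiagram{3}&&\ydiagram{1+1,2}&&\ydiagram{2,1}&&\ydiagram{1,1,1}
\end{array}
\]
\end{example}

\subsection{Rees Algebras and Symmetric Powers}

Theorem \ref{thm:introEHU} and its proof also give information about equations. Write $U=I_d$ and present the Rees algebra $\bigoplus_tI^t$ as a quotient of $S\otimes_\kk\Sym(U)$.

\begin{theorem}\label{thm:introRees}
Let $I\subset S$ satisfy the hypotheses of Conjecture \ref{conj:EHU}, with $n\geq2$.
\begin{enumerate}
\item The defining ideals of the Rees algebra and of the fiber ring $\kk[U]$ are generated by elements of degree at most $n$ in $U$.
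\item If $t\geq n/s$ and $t!$ is invertible in $\kk$, then the kernel of $\Sym^t_S(I)\to I^t$ is concentrated in degree $td$, and $\Sym_S^t(I)$ is a Koszul module.
\end{enumerate}
\end{theorem}

For $s\geq n/2$, the behavior in (2) is the ``instant elimination'' of \cite{EHU}. We also prove Theorem \ref{thm:introReg} under a linearity hypothesis on sheaves only, provided that $(j-1)!$ is invertible. We do not know whether the assumptions on the characteristic in these two supplements can be removed.

\subsection{Organization of Paper}

Section \ref{sec:partial} fixes notation and proves the local cohomology estimate for tensor products of partial resolutions. Section \ref{sec:ribbon} constructs ribbon cycles. In Section \ref{sec:powers} the two are combined to prove Theorems \ref{thm:introEHU} and \ref{thm:introReg}. Section \ref{sec:applications} contains the applications, including Theorem \ref{thm:introRees}. The proofs use only standard facts about local cohomology and regularity, for which see \cite{Eis}.

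\section{Partial Resolutions and Local Cohomology}\label{sec:partial}

In this section, we introduce the complexes that replace free resolutions in our argument, and we bound the homology of their tensor products.

\begin{conv}
Throughout, $\kk$ is a field and $R$ is a commutative $\kk$-algebra generated by finitely many elements of degree $1$, with homogeneous maximal ideal $\m$. The ideal $I\subset\m$ is homogeneous and $R/I$ has finite length. The module $G$ is finitely generated and graded. Unadorned tensor products are over $R$, and all maps preserve degrees.
\end{conv}

\begin{notation}
For a graded module $H$, put $\topd H:=\sup\{e\mid H_e\neq0\}$. The \defi{regularity} of $G$ is
$$\reg G:=\max_i\{\topd H^i_\m(G)+i\}.$$
For a finitely generated graded free module $E$, let $\deg E$ be the largest degree of a basis element. All three numbers are $-\infty$ for the zero module. Note that
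\begin{equation}\label{eq:free}
\topd H^i_\m(E\otimes G)=\deg E+\topd H^i_\m(G).
\end{equation}
\end{notation}

\begin{definition}
A \defi{partial resolution of length $p\geq1$} of $R/I$ is a complex of finitely generated graded free modules
$$F:\quad 0\to F_p\xrightarrow{\partial}\cdots\xrightarrow{\partial}F_1\xrightarrow{\partial}F_0=R\to0$$
such that $\partial F_1=I$ and $H_l(F)$ has finite length for $l<p$. Some of the terms may be zero.

The ideal $I$ is \defi{virtually linear for $s$ steps}, in degree $d$, if $R/I$ has a partial resolution of length $s+1$ in which $F_l$ is generated in degree $d+l-1$ for $1\leq l\leq s+1$.
\end{definition}

If $1\leq p'\leq p$, then the subcomplex $F_{\leq p'}$ is a partial resolution of length $p'$. If the resolution of $I$ is linear for $s\geq1$ steps, then the terms of homological degree $\leq s+1$ in the minimal resolution of $R/I$ show that $I$ is virtually linear for $s$ steps. In that case we have in addition $H_1(F)=0$.

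\begin{obs}\label{obs:split}
Let $C$ be a tensor product of partial resolutions whose lengths add up to $N$. Then $H_l(C\otimes G)$ has finite length for all $l\neq N$.
\end{obs}

\begin{proof}
Localize at a prime $\mathfrak p\neq\m$. A partial resolution of length $p$ becomes a complex of free modules that is exact in all degrees below $p$, including degree $0$. Splitting it from the right shows that it is homotopy equivalent to a free module placed in degree $p$. So $(C\otimes G)_{\mathfrak p}$ has homology only in degree $N$.
\end{proof}

The following lemma is a version of the argument in \cite{GLP}. We include the proof because the exact numerical range matters.

\begin{lemma}\label{lem:GLP}
Let $C$ be a tensor product of partial resolutions whose lengths add up to $N$, and let $n=\dim G$. If $q\geq0$ and $q+n\leq N$, then
$$\topd H_q(C\otimes G)\leq\max_{0\leq i\leq n}\{\deg C_{q+i}+\topd H^i_\m(G)\}.$$
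\end{lemma}

\begin{proof}
Write $D=C\otimes G$, let $B_l\subset D_l$ be the boundaries, and put $W_l=D_l/B_l$. There are exact sequences
$$0\to B_l\to D_l\to W_l\to0\qquad\text{and}\qquad0\to H_{l+1}(D)\to W_{l+1}\to B_l\to0.$$
All of these modules have dimension at most $n$, so their local cohomology vanishes above degree $n$. Fix an integer $e$ larger than the asserted bound. By \eqref{eq:free}, we have $H^i_\m(D_{q+i})_e=0$ for $0\leq i\leq n$.

We show that $H^i_\m(W_{q+i})_e=0$ by descending induction on $i$. For $i=n$, this module is a quotient of $H^n_\m(D_{q+n})_e$. For $i<n$, the first sequence embeds it in $H^{i+1}_\m(B_{q+i})_e$, and the second gives an exact sequence
$$H^{i+1}_\m(W_{q+i+1})_e\to H^{i+1}_\m(B_{q+i})_e\to H^{i+2}_\m(H_{q+i+1}(D))_e.$$
The left term is zero by induction. If $i+1=n$, the right term is zero because $i+2>n$. If $i+1<n$, then $q+i+1<N$, and the right term is zero by Observation \ref{obs:split}. This completes the induction.

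Finally, $H_q(D)$ has finite length: either $n=0$, or $q<N$ and Observation \ref{obs:split} applies. It is therefore a submodule of $H^0_\m(W_q)$, which vanishes in degree $e$.
\end{proof}

\section{Ribbon Cycles}\label{sec:ribbon}

In this section, we produce enough cycles in a tensor product of partial resolutions to cover $I^{j-1}G/I^jG$. Recall that a \defi{ribbon diagram} is a connected skew shape with no $2\times2$ block. We number its boxes $1,\dots,j$ from southwest to northeast. The diagram is determined by saying, for each $l<j$, whether the boxes $l$ and $l+1$ lie in the same row or in the same column.

\begin{construction}\label{cons:ribbon}
Let $j\geq2$, and let $u_1,\dots,u_{j-1}\in R$ be homogeneous. Consider the $j$ Koszul complexes
$$K^1=K(u_1),\qquad K^l=K(u_{l-1},u_l)\ \ (1<l<j),\qquad K^j=K(u_{j-1}).$$
Each $u_l$ occurs in exactly two of them. Call the corresponding exterior generators $a_l\in K^l$ and $b_l\in K^{l+1}$, so that $\partial a_l=\partial b_l=u_l$. The tensor product $K=K^1\otimes\cdots\otimes K^j$ is a DG-algebra, and each $a_l-b_l$ is a cycle in it. The \defi{ribbon cycle} of $u_1,\dots,u_{j-1}$ is the product
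$$z:=(a_1-b_1)(a_2-b_2)\cdots(a_{j-1}-b_{j-1})\in K_{j-1}.$$
Its expansion has one term for each ribbon with $j$ boxes: choose $a_l$ if the boxes $l$ and $l+1$ share a row, and $-b_l$ if they share a column.
\end{construction}

\begin{obs}\label{obs:row}
The component of $z$ in $K^1_1\otimes\cdots\otimes K^{j-1}_1\otimes K^j_0$ is the term of the one-row ribbon, namely $a_1\otimes\cdots\otimes a_{j-1}\otimes1$.
\end{obs}

\begin{proof}
A term in this component has degree $0$ in $K^j$, so it uses $a_{j-1}$ and not $b_{j-1}$. If it uses $a_l$ with $l>1$, then it cannot use $b_{l-1}$, because its degree in $K^l$ is $1$. So it uses $a_{l-1}$, and we conclude by descending induction.
\end{proof}

The next proposition is the heart of the paper.

\begin{prop}\label{prop:onto}
Let $F$ be a partial resolution of $R/I$ of length $p$. Let $1\leq j\leq t$ and $1\leq p_1,\dots,p_t\leq p$, and put
$$C=F_{\leq p_1}\otimes\cdots\otimes F_{\leq p_t}.$$
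Assume one of the following:
\begin{enumerate}
\item $H_1(F)=0$, and $p_l\geq2$ for $1<l<j$;
\item $I$ is generated in a single degree, and $(j-1)!$ is invertible in $\kk$.
\end{enumerate}
Then there is a surjection of graded modules
$$\Theta\colon H_{j-1}(C\otimes G)\twoheadrightarrow I^{j-1}G/I^jG.$$
\end{prop}

\begin{proof}
\textbf{The map.} Define $\Theta$ on $C_{j-1}\otimes G$ as follows. On the summand $F_1^{\otimes(j-1)}\otimes F_0^{\otimes(t-j+1)}\otimes G$, put
$$\Theta(e_1\otimes\cdots\otimes e_{j-1}\otimes1\otimes\cdots\otimes1\otimes g)=\partial(e_1)\cdots\partial(e_{j-1})\,g\pmod{I^jG}.$$
On all other summands let $\Theta$ be zero. A summand of $C_j\otimes G$ can map to the distinguished summand in only two ways. Either one of its first $j-1$ factors is $F_2$, and the composite with $\Theta$ vanishes because $\partial^2=0$. Or one of its later factors is $F_1$, and the composite vanishes because it acquires one more element of $I$. So $\Theta$ kills boundaries and is defined on homology. For $j=1$ it is clearly surjective, so let $j\geq2$.

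\textbf{Surjectivity under (1).} Take homogeneous $u_1,\dots,u_{j-1}\in I$, and choose homogeneous $e_l\in F_1$ with $\partial e_l=u_l$. For $1<l<j$, the element $u_{l-1}e_l-u_le_{l-1}$ is a cycle of $F_1$, so it equals $\partial f_l$ for some homogeneous $f_l\in F_2$. The assignments
$$1\mapsto1,\qquad a_l\mapsto e_l,\qquad b_{l-1}\mapsto e_{l-1},\qquad b_{l-1}a_l\mapsto f_l$$
define a chain map $K^l\to F_{\leq p_l}$ for each $l\leq j$. Here the generators that do not exist for $l=1$ or $l=j$ are omitted. Apply the tensor product of these maps to the ribbon cycle $z$, and then tensor with $1^{\otimes(t-j)}\otimes g$ for $g\in G$. The result is a cycle of $C\otimes G$. By Observation \ref{obs:row}, its image under $\Theta$ is $u_1\cdots u_{j-1}g$. These elements generate $I^{j-1}G$.

\textbf{Surjectivity under (2).} Let $I$ be generated in degree $d$, and take $u\in I_d$. Repeat the construction with all $u_l$ equal to $u$ and all $e_l$ equal. Now $u_{l-1}e_l-u_le_{l-1}=0$, so we may take $f_l=0$, and no hypothesis on $H_1(F)$ or on $p_l$ is needed. Hence $u^{j-1}g$ lies in the image of $\Theta$. Since $(j-1)!$ is invertible, the polarization identity shows that the powers $u^{j-1}$ with $u\in I_d$ generate $I^{j-1}$.
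\end{proof}

\begin{remark}
In a full resolution, the path on $1,\dots,j$ that underlies Construction \ref{cons:ribbon} could be replaced by any tree. A vertex of valence $v$ would then call for the module $F_v$. Using a path is what keeps the cycles inside $F_{\leq2}^{\otimes j}$.
\end{remark}

\section{Powers of Partly Linear Ideals}\label{sec:powers}

In this section, we prove the main results. The following statement contains Theorem \ref{thm:introReg}.

\begin{theorem}\label{thm:main}
Let $I$ be generated in degree $d$, let $s,j\geq1$, and let $n=\dim G$. Assume one of the following:
\begin{enumerate}
\item the resolution of $I$ over $R$ is linear for $s$ steps;
\item $I$ is virtually linear for $s$ steps, and $(j-1)!$ is invertible in $\kk$.
\end{enumerate}
If $t\geq j$ is an integer with $(s+1)t\geq n+j-1$, then
$$\topd(G/I^jG)\leq\reg G+t(d-1)+j-1.$$
\end{theorem}

\begin{proof}
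Let $F$ be a partial resolution of length $s+1\geq2$ with $F_l$ generated in degree $d+l-1$ for $l\geq1$. In case (1) we take it with $H_1(F)=0$. Put $C=F^{\otimes t}$. Since $d\geq1$, the inequality $\deg F_l\leq(d-1)+l$ holds for all $l$, including $l=0$. Therefore
\begin{equation}\label{eq:degC}
\deg C_l\leq t(d-1)+l\quad\text{for all } l.
\end{equation}
Let $1\leq h\leq j$. By Proposition \ref{prop:onto}, the module $I^{h-1}G/I^hG$ is a quotient of $H_{h-1}(C\otimes G)$. We have $(h-1)+n\leq(s+1)t$, so Lemma \ref{lem:GLP} applies and gives
\begin{align*}
\topd(I^{h-1}G/I^hG)&\leq\max_i\{t(d-1)+h-1+i+\topd H^i_\m(G)\}\\
&=\reg G+t(d-1)+h-1.
\end{align*}
These modules, for $h=1,\dots,j$, are the factors of a filtration of $G/I^jG$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:introReg}]
Take $t=\tau$ in Theorem \ref{thm:main}. For the last assertion take $G=S$, and use that $\reg S=0$ and $\reg I^j=\topd(S/I^j)+1$.
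\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:introEHU}]
Let $t$ be a positive integer with $st\geq n-1$. Then $(s+1)t\geq n+t-1$, so Theorem \ref{thm:main} with $G=S$ and $j=t$ gives
$$\topd(S/I^t)\leq t(d-1)+t-1=td-1.$$
Thus $\m^{td}\subset I^t$, and the opposite inclusion is clear. Optimality is shown in Example \ref{ex:sharp}.
\end{proof}

\begin{example}\label{ex:sharp}
Truncations of complete intersections show that the bounds cannot be lowered. Fix $a\geq1$, put $d=(s+1)a+1$, and let
$$J=(x_1^{a+1},\dots,x_n^{a+1}),\qquad I=J\cap\m^d.$$
Consider the exact sequence
$$\tor^S_{l+1}(J/I,\kk)\to\tor_l^S(I,\kk)\to\tor_l^S(J,\kk).$$
The left term lives in degrees $\leq d+l$, because $\topd(J/I)\leq d-1$. The right term lives in degree $(l+1)(a+1)$, which is at most $d+l$ for $l\leq s$. So the resolution of $I$ is linear for $s$ steps.

The monomial $x_1^{j(a+1)-1}(x_2\cdots x_n)^a$ is not in $J^j$, and hence not in $I^j$. Computing its degree gives
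$$\topd(S/I^j)\geq(n+j-1)a+j-1=\frac{n+j-1}{s+1}(d-1)+j-1.$$
If $js<n-1$, this is at least $jd$, so $I^j\neq\m^{jd}$. Combined with the trivial bound $\reg I^j\geq jd$, the inequality also shows that $\reg I^j=\tau(d-1)+j$ whenever $s+1$ divides $n+j-1$.
\end{example}

\section{Applications}\label{sec:applications}

In this section, we collect consequences of Theorem \ref{thm:main} and of its proof. From Subsection \ref{subsec:shifts} on, the ambient ring is $S=\kk[x_1,\dots,x_n]$.

\subsection{Koszul Modules Over Koszul Algebras}

Over a general algebra, the conjecture survives with a correction that depends only on the ring.

\begin{cor}\label{cor:koszul}
Let $n=\dim R$ and $\rho=\reg R$. Let $I$ be generated in degree $d$, with resolution over $R$ linear for $s\geq1$ steps. Then
$$\m^\rho I^t=\m^{td+\rho}\quad\text{for all positive integers } t\geq(n-1)/s.$$
In particular, if $R$ is a Koszul algebra, then $\m^\rho I^t$ is a Koszul $R$-module.
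\end{cor}

\begin{proof}
Theorem \ref{thm:main} with $G=R$ and $j=t$ shows that $I^t$ contains $R_{td+\rho}$. Since $I^t$ is generated in degree $td$, its component of degree $td+\rho$ generates $\m^\rho I^t$. The powers of $\m$ are Koszul modules over a Koszul algebra.
\end{proof}

In the Koszul case, the $i$th term of the minimal resolution of $\m^\rho I^t$ is thus $R\otimes_\kk\bbs_R^{(1^i,td+\rho)}$, in the ribbon notation of \cite[Subsection 6.1]{VdB}.

\begin{example}
The exponent $\rho$ cannot be decreased. Let $R$ be Cohen--Macaulay of positive dimension, and let $I$ be generated by a system of parameters consisting of linear forms. Its resolution is a Koszul complex, so it is linear. Each $I^{h-1}/I^h$ is a sum of copies of $(R/I)(1-h)$, and $\topd(R/I)=\rho$. So $I^t$ does not contain $R_{t+\rho-1}$.
\end{example}

\subsection{Arbitrary Shifts}\label{subsec:shifts}

Linearity entered the proof only through \eqref{eq:degC}. Without it, we obtain subadditivity inequalities for the maximal shifts $T_l:=\topd\tor_l^S(S/I,\kk)$.

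\begin{cor}\label{cor:shifts}
Let $I\subset S$ be any homogeneous $\m$-primary ideal. Let $1\leq j\leq t$, and let $p_1,\dots,p_t\in\{1,\dots,n\}$ have sum $n+j-1$, with $p_l\geq2$ for $1<l<j$. Then
$$\topd(I^{j-1}/I^j)\leq T_{p_1}+\cdots+T_{p_t}-n.$$
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:onto}(1) to the minimal resolution $F$ of $S/I$, and Lemma \ref{lem:GLP} with $G=S$ and $q=j-1$. The only nonzero local cohomology module of $S$ is $H^n_\m(S)$, which ends in degree $-n$. The relevant term of $C$ is $C_{n+j-1}=F_{p_1}\otimes\cdots\otimes F_{p_t}$.
\end{proof}

\begin{remark}
For $j=1$, this reads $T_n\leq T_{p_1}+\cdots+T_{p_t}$. That case needs no ribbon cycles. It is a direct extension of the two-term inequality of \cite{EHU}, and we claim no novelty for it or for the case $j=1$ of Theorem \ref{thm:main}.
\end{remark}

\subsection{Equations of the Rees Algebra}

Let $I$ be as in Theorem \ref{thm:introRees}, and put $U=I_d$ and $P=\Sym_\kk(U)$. As a graded $P$-module, the Rees algebra is the direct sum of the strands
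$$B^{(c)}:=\bigoplus_{t\geq0}(I^t)_{td+c}\qquad(c\geq0),$$
each graded by $t$. The strand $B^{(0)}$ is the fiber ring $\kk[U]$.

\begin{cor}\label{cor:rees}
For all $c\geq0$, the regularity of the $P$-module $B^{(c)}$ is at most
$$\max\left\{\left\lceil\frac{n-1}{s}\right\rceil,\ n-\left\lceil\frac nd\right\rceil\right\}\leq n-1.$$
\end{cor}

\begin{proof}
Put $\widetilde B=\bigoplus_{t\in\bbz}S_{td+c}$. The ideal generated by $U$ is $\m$-primary, so $\widetilde B$ is finitely generated over $P$, and $H^i_{P_+}(\widetilde B)_t=H^i_\m(S)_{td+c}$. This vanishes unless $i=n$ and $t\leq-\lceil n/d\rceil$. By Theorem \ref{thm:introEHU}, the quotient $\widetilde B/B^{(c)}$ has finite length and vanishes in degrees $t\geq\lceil(n-1)/s\rceil$. Since $n\geq2$, the only local cohomology modules of $B^{(c)}$ that can be nonzero are
$$H^1_{P_+}(B^{(c)})=\widetilde B/B^{(c)}\quad\text{and}\quad H^n_{P_+}(B^{(c)})=H^n_{P_+}(\widetilde B).$$
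The bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:introRees}(1)]
The module $B^{(c)}$ is minimally generated by $S_c$, in degree $0$. By Corollary \ref{cor:rees}, the kernel of $S_c\otimes_\kk P\to B^{(c)}$ is generated in degrees $\leq n$. For $c=0$ this kernel is the ideal of the fiber ring, and the sum of the kernels over all $c$ is the ideal of the Rees algebra.
\end{proof}

\subsection{Symmetric Powers}

We write $[u]$ for an element $u\in I$ viewed in $\Sym^1_S(I)$. Since $u[v]=v[u]$, there are well-defined \defi{downgrading maps} (see \cite{HSV})
$$\lambda\colon\Sym_S^j(I)\to\Sym_S^{j-1}(I),\qquad[u_1][u_2]\cdots[u_j]\mapsto u_1[u_2]\cdots[u_j].$$
Their $j$-fold composite is the natural map onto $I^j\subset S$. Let $\cA_j\subset\Sym^j_S(I)$ be the kernel of that composite.

\begin{theorem}\label{thm:sym}
Let $I\subset S$ satisfy the hypotheses of Conjecture \ref{conj:EHU}, and assume that $j!$ is invertible in $\kk$. If $t\geq j$ and $(s+1)t\geq n+j$, then
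$$\topd\cA_j\leq t(d-1)+j.$$
\end{theorem}

\begin{proof}
Let $L_h$ be the kernel of $\lambda$ on $\Sym^h_S(I)$, so that $L_1=0$. Filtering $\cA_j$ by the kernels of the powers of $\lambda$ gives factors that embed in $L_2,\dots,L_j$. Let $F$ and $C=F^{\otimes t}$ be as in the proof of Theorem \ref{thm:main}(1). For $h\leq j$, Lemma \ref{lem:GLP} and \eqref{eq:degC} give $\topd H_h(C)\leq t(d-1)+h$. So it suffices to show, for $2\leq h\leq j$, that $L_h$ lies in the image of a map $\Psi\colon H_h(C)\to\Sym^h_S(I)$.

\textbf{The map.} Call a summand of $C_h$ \emph{distinguished} if it has $F_1$ in positions $1,\dots,h-1$ and in exactly one further position, and $F_0$ elsewhere. On such a summand, let $\Psi$ send $e_1\otimes\cdots\otimes e_h$ (with the factors $1\in F_0$ suppressed) to $[\partial e_1]\cdots[\partial e_h]$. Let $\Psi$ be zero on the other summands.

There are two kinds of summands of $C_{h+1}$ that map to distinguished ones. Those of the first kind have a factor $F_2$, and on them $\Psi\partial=0$ because $\partial^2=0$. Those of the second kind have $F_1$ in positions $1,\dots,h-1$ and in two further positions. These two positions contribute with opposite signs, so $\Psi\partial$ takes values in multiples of $u[v]-v[u]=0$. Thus $\Psi$ is defined on $H_h(C)$.

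\textbf{The cycles.} The symmetric group acts on the complex $F^{\otimes h}$ with the Koszul sign rule. Let $\varepsilon=\frac1{h!}\sum_\sigma\sgn(\sigma)\sigma$, which is a chain map. It acts as the ordinary symmetrizer on $F_1^{\otimes h}$. It kills every summand with two factors $F_0$, since the transposition of those factors acts trivially there.

Let $\xi\in L_h$, and lift it to $x\in F_1^{\otimes h}$. Moving the factor $F_0$ to the front in each term of $\partial x$ gives $\varepsilon\partial x=\varepsilon(1\otimes x')$, where $x\mapsto x'$ is the map
$$e_1\otimes\cdots\otimes e_h\mapsto\sum_l\partial(e_l)\,e_1\otimes\cdots\otimes\widehat{e_l}\otimes\cdots\otimes e_h.$$
The image of $x'$ in $\Sym^{h-1}_S(I)$ is $h\lambda(\xi)=0$. Since $I=F_1/\partial F_2$, the image of $x'$ in $\Sym_S^{h-1}(F_1)$ agrees with that of a sum $\sum_i\partial f_i\otimes w_i$, where $f_i\in F_2$ and $w_i\in F_1^{\otimes(h-2)}$. The element $\varepsilon(1\otimes x')$ depends only on this image. Put $y=\sum_i1\otimes f_i\otimes w_i$. The terms of $\partial y$ in which $w_i$ is differentiated have two factors $F_0$, so
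$$\varepsilon\partial y=\sum_i\varepsilon(1\otimes\partial f_i\otimes w_i)=\varepsilon(1\otimes x')=\varepsilon\partial x.$$
Hence $\varepsilon(x-y)\otimes1^{\otimes(t-h)}$ is a cycle of $C$. Every term of $\varepsilon y$ has a factor $F_2$, so $\Psi$ sends this cycle to $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:introRees}(2)]
For $st\geq n$, Theorem \ref{thm:sym} with $j=t$ gives $\topd\cA_t\leq td$. As $\Sym_S^t(I)$ is generated in degree $td$, the module $\cA_t$ is a sum of copies of $\kk(-td)$. By Theorem \ref{thm:introEHU}, $\Sym^t_S(I)$ is an extension of $\m^{td}$ by this module. Both are Koszul modules generated in degree $td$, and so is the extension.
\end{proof}

\subsection{Syzygy Bundles}

We end with the geometric form of Theorem \ref{thm:main}(2). Let $U\subset H^0(\bbp^m,\OO(d))$ be a base point free linear system, with $m\geq1$. Its \defi{syzygy bundle} $M_U$ is defined by
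$$0\to M_U\to U\otimes_\kk\OO\to\OO(d)\to0.$$
For $d=1$, this is the tautological subbundle whose Schur functors are studied in \cite{VdB}.

\begin{cor}\label{cor:bundle}
Assume that $\kk$ has characteristic $0$ and that $M_U(1)$ is globally generated. Then
$$\Sym^t_\kk(U)\to H^0(\bbp^m,\OO(td))$$
is surjective for all $t\geq m$.
\end{cor}

\begin{proof}
Let $n=m+1$. The sections of $M_U(1)$ give a partial resolution
$$0\to H^0(M_U(1))\otimes_\kk S(-d-1)\to U\otimes_\kk S(-d)\to S\to0$$
of length $2$. So the ideal generated by $U$ is virtually linear for one step. Apply Theorem \ref{thm:main}(2) with $s=1$, $G=S$ and $j=t$.
\end{proof}

\begin{example}
Let $V_e$ be the space of binary forms of degree $e$ in characteristic $0$, and let $\bbp^m$ be the space of lines in $V_m$. Let $U\cong V_{md}^*$ be the linear system of the map $f\mapsto f^d$. The Jacobian $g\mapsto f_xg_y-f_yg_x$ defines a map of bundles
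$$V_{md}\otimes_\kk\OO\to V_{md+m-2}\otimes_\kk\OO(1),$$
whose kernel at each point $f$ is the line spanned by $f^d$. Dualizing shows that $M_U(1)$ is globally generated. By Corollary \ref{cor:bundle}, the map
$$\Sym^m(V_{md}^*)\to\Sym^{md}(V_m^*)$$
is surjective. Both sides have dimension $\binom{md+m}{m}$, so it is an isomorphism. This recovers a form of Hermite reciprocity proved in \cite{RSWY}. It also shows that for $t=m$ the source and target in Corollary \ref{cor:bundle} can have exactly the same dimension.
\end{example}

\begin{question}
Does Corollary \ref{cor:bundle} hold in every characteristic? Does Theorem \ref{thm:introEHU} hold for a product of $t$ different ideals, all with the same $d$ and $s$?
\end{question}

\end{document}
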